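\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bq}{\mathbf{q}}

\begin{document}

\title{Global counterexamples to uniqueness for the zero-frequency Calder\'on problem with continuous conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^3$ be any smooth bounded domain. We construct a one-parameter family $(\gamma_s)$ of continuous, uniformly elliptic, anisotropic conductivities on $\overline\Omega$ which are pairwise non-isometric (see Definition \ref{iso}), and whose DN maps at zero frequency, measured on the whole boundary, satisfy
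\[
\Lambda_{\gamma_s}=\Lambda_{\gamma_{s'}}\quad\text{for all } s,s'.
\]
Outside an arbitrarily small ball, they can be taken equal to any given continuous conductivity.
\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{The anisotropic Calder\'on problem at zero frequency.}

This paper shows that the classical anisotropic Calder\'on problem, with full data and at zero frequency, has a negative answer for continuous conductivities in dimension three. We first fix the setting.

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. A \emph{conductivity} is a bounded measurable field $\gamma$ of real symmetric matrices which is uniformly positive definite. For $g\in H^{1/2}(\partial\Omega)$, let $u_g\in H^1(\Omega)$ be the solution of
\begin{equation}
-{\rm div}(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega .
\end{equation}
The Dirichlet-to-Neumann (DN) map is given by
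\begin{equation}
\langle\Lambda_\gamma g\,|\,h\rangle=\int_\Omega\gamma\nabla u_g\cdot\nabla v\,dX,\qquad v\in H^1(\Omega),\quad v_{|\partial\Omega}=h .
\end{equation}

\subsection{Invariance by changes of variables and the conjecture for continuous conductivities.}

A change of variables $\Psi$ preserves the Dirichlet energy if $\gamma$ is replaced by
\begin{equation}\label{push}
\Psi_*\gamma=\Big(\frac{D\Psi\,\gamma\,(D\Psi)^T}{|\det D\Psi|}\Big)\circ\Psi^{-1}.
\end{equation}
Hence $\Lambda_{\Psi_*\gamma}=\Lambda_\gamma$ whenever $\Psi$ is a bi-Lipschitz homeomorphism of $\overline\Omega$ fixing the boundary. Since our purpose is to disprove uniqueness, we adopt a generous notion of equivalence.

\begin{defi}\label{iso}
Two conductivities are isometric if one is the image of the other, in the sense of (\ref{push}), under a bi-Lipschitz homeomorphism of $\overline\Omega$, which need not fix the boundary.
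\end{defi}

To $\gamma$ corresponds the Riemannian metric $(\det\gamma)\gamma^{-1}$, and isometric conductivities give isometric metrics. For continuous metrics, the anisotropic Calder\'on conjecture implies the following statement.

\begin{conjecture}\label{conj}
Two continuous conductivities on $\overline\Omega$ with the same DN map are isometric.
\end{conjecture}

\subsection{A short survey of related results.}

In the plane, uniqueness up to a change of variables holds for bounded measurable conductivities \cite{ALP}. In dimension at least three, it was proved for analytic metrics under geometric hypotheses in \cite{LeU}, and the smooth case is settled in the recent preprint \cite{O1}. For scalar conductivities, uniqueness is known in the smooth \cite{SU} and Lipschitz \cite{CR} classes, and in $C^{\alpha}$ for $\alpha>0.815$ in dimension three \cite{Liu}.

Each of the known counterexamples gives up one feature of Conjecture \ref{conj}. Those of \cite{GLU} are not uniformly elliptic. Those of \cite{DKN} are H\"older continuous, but concern local data. Daud\'e, Helffer, Kamran and Nicoleau \cite{DHKN} treat full data with $C^k$ conductivities, and their result is extended to Gevrey classes in \cite{DEHKN}, but the frequency must be non-zero.

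The closest result is \cite{O2}, which gives two bounded measurable scalar conductivities in $\R^3$ with the same full DN map; see also \cite{Rev}. These are assembled from infinitely many rescaled copies of one block, so that their oscillation does not decay at small scales. To our knowledge, no counterexample with full data at zero frequency was known for continuous real conductivities.

\section{Statement of the main result.}

\begin{thm}\label{main}
Let $\Omega\subset\R^3$ be a smooth bounded domain, let $\gamma$ be a continuous conductivity on $\overline\Omega$, and let $\mathcal O\Subset\Omega$ be a ball. There is a family $(\gamma_s)$ of continuous conductivities on $\overline\Omega$, indexed by an open interval and equal to $\gamma$ outside $\mathcal O$, such that $\Lambda_{\gamma_s}$ does not depend on $s$, while $\gamma_s$ and $\gamma_{s'}$ are not isometric for $s\ne s'$.
\end{thm}

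Thus Conjecture \ref{conj} is false on every such domain.

Our starting point is the idea of \cite{DHKN}: rescale the conductivity conformally, and absorb the resulting defect in the Jacobian of a change of variables. Here the defect is an unbounded weight, which gives positive capacity to a circle. A homeomorphism whose Jacobian is comparable to the cube of the weight turns it into a continuous conductivity, and the circle into a curve $K$. We then arrange that \emph{every} solution is constant on $K$. A conformal factor whose source is carried by $K$ is then invisible.

The principle behind this last step is due to \cite{O2}, where a Cantor set plays the role of $K$. Our homeomorphism is a snowflake map in the spirit of \cite{DT}; for the transport of elliptic operators by such maps, see \cite{DM}. We also use the method of Pli\'s and Miller \cite{Pl,Mi} (see also \cite{KLP}), which makes one solution vanish at a finite distance by repeatedly raising its frequency.

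The main new ingredient is Proposition \ref{screen}, which does this for all the Fourier modes of $K$ at once. They cannot be treated in turn: the $n$-th mode needs a layer of thickness at least of order $1/n$, and $\sum 1/n=\infty$. We therefore treat them in large groups, by polynomial interpolation in the frequency variable. This succeeds only after the frequencies, which lie on a line, have been rearranged into squares.

\section{Conformal rescalings and an adapted homeomorphism.}

\subsection{Invisible conformal factors.}

Let $D\subset\R^3$ be a smooth bounded domain, $\gamma^0$ a continuous conductivity on $\overline D$, and $0\le m\in L^\infty(D)$. Set
\[
\E_D(u,v)=\int_D(\gamma^0\nabla u\cdot\nabla v+muv)\,dX .
\]
We call $u\in H^1(D)$ a \emph{solution} in an open set $U\subset D$ if $\E_D(u,\cdot)$ vanishes on $H^1_0(U)$. Solutions are continuous in $U$. Solutions in $D$ with smooth boundary values are continuous on $\overline D$, and the solution $c$ with boundary value $1$ is positive \cite[Chapter 8]{GT}.

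\begin{lemma}\label{conf}
Let $K\subset D$ be compact. Assume that
\begin{enumerate}
\item[(i)] the restriction to $K$ of every solution in $D$ is a multiple of $c_{|K}$;
\item[(ii)] $w\in H^1(D)\cap C(\overline D)$ is real, vanishes near $\partial D$, and is a solution in $D\setminus K$.
\end{enumerate}
Then, for small $s$, the conductivities $(c+sw)^2\gamma^0$ all have the same DN map on $\partial D$.
\end{lemma}

\begin{proof}
Put $c_s=c+sw>0$. Let $u$ be the solution in $D$ with a given smooth boundary value. Write $u=\kappa c+u'$ with $\kappa$ constant and $u'=0$ on $K$. For $\varphi\in C_0^\infty(D)$, the product rule gives the conformal identity
\[
\int_D c_s^2\,\gamma^0\nabla(u'/c_s)\cdot\nabla\varphi\,dX=\E_D(u',c_s\varphi)-\E_D(c_s,u'\varphi).
\]
The first term vanishes because $u'$ is a solution in $D$. The function $u'\varphi\in H^1(D)$ is continuous and vanishes on $K$ and near $\partial D$. It therefore belongs to $H^1_0(D\setminus K)$, and the second term vanishes too.

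So $\kappa+u'/c_s$ solves the conductivity equation for $c_s^2\gamma^0$. Near $\partial D$, this function equals $u/c$ and the conductivity equals $c^2\gamma^0$. Its Cauchy data are thus independent of $s$, and we conclude by density.
\end{proof}

\subsection{Absorbing an unbounded factor.}

Let $\mathbb M=\R^2\times(\R/2\pi\Z)$ carry the flat metric. We write $X=(\zeta,x)$ and $r=|\zeta|$.

\begin{lemma}\label{snow}
There are a smooth positive function $f$ on $(0,1]$ and a homeomorphism $\Psi$ of $\mathbb M$, equal to the identity for $r\geq1$ and a smooth diffeomorphism on $\{r>0\}$, such that:
\begin{enumerate}
\item[(i)] $\int_0^1\frac{dr}{rf(r)}<\infty$, $f(r)\le C(1+\log^2r)$, and $|D\Psi|\le Cf$;
\item[(ii)] the curve $\Psi(\{r=0\})$ has zero two-dimensional Hausdorff measure;
\item[(iii)] $\Psi_*(f\,{\rm Id})$ extends across this curve as a continuous conductivity.
\end{enumerate}
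\end{lemma}

\begin{proof}
For small $\theta$, let $h_\theta(x)=(\theta\cos x,\theta\sin x,x)$ and $\sigma=\sqrt{1+\theta^2}$. Let $R_\theta(x)$ be the rotation of smallest angle taking $(0,0,1)$ to $h_\theta'(x)/\sigma$. Fix $\chi\in C_0^\infty([0,1))$ equal to $1$ near $0$, and put
\[
\psi^\theta(X)=X+\chi(r)\big(h_\theta(x)+\sigma R_\theta(x)(\zeta,0)-X\big).
\]
The map $\psi^\theta-{\rm Id}$ is periodic in $x$ and is $O(\theta)$ in $C^2$. So $\psi^\theta$ is a diffeomorphism preserving $\{r\le1\}$, and on this set
\begin{equation}\label{Dpsi}
D\psi^\theta=\sigma\big(R_\theta(x)+O(\theta r)\big).
\end{equation}
Fix a large $j_0$. For $j\ge j_0$, put $r_j=1/j!$ and define $\theta_j=O(j^{-1/2})$ by $\sigma_j=j^2/(j-1)^2$. Set
\[
\psi_j(X)=r_j\psi^{\theta_j}(X/r_j),\qquad \Psi_j=\psi_{j_0}\circ\dots\circ\psi_j,\qquad F_j=\prod_{i=j_0}^j\sigma_i=\frac{j^2}{(j_0-1)^2}.
\]
These maps are defined on $\mathbb M$ because $1/r_j$ is an integer, and $\Psi_j=\Psi_{j-1}$ for $r\ge r_j$. If $r(X)\le r_j$ and $i<j$, the point $\psi_{i+1}\circ\dots\circ\psi_j(X)$ lies in $\{r\le r_{i+1}\}$. By (\ref{Dpsi}),
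\begin{equation}\label{prod}
D\Psi_j(X)=F_j\prod_{i=j_0}^j(R_i+E_i),\qquad |E_i|\le Ci^{-3/2}\ \ (i<j),\qquad |E_j|\le Cj^{-1/2},
\end{equation}
where the $R_i$ are rotations. The product and its inverse are bounded.

It follows that $|D\Psi_j|\le Cj^2$ and $|(D\Psi_j)^{-1}|\le C$ everywhere, and that $|\Psi_j-\Psi_{j-1}|\le Cj^2r_j$. So $\Psi_j$ converges uniformly to a homeomorphism $\Psi$, which equals $\Psi_j$ for $r\ge r_{j+1}$. The image of the axis lies in $\Psi_j(\{r\le r_{j+1}\})$, which is covered by $C/r_{j+1}$ balls of radius $Cj^2r_{j+1}$. This proves (ii).

Choose $f$ with $F_j\le f\le F_{j+1}$ on $[r_{j+1},r_j]$. Then (i) follows from (\ref{prod}) and $\sum j^{-2}\log(j+1)<\infty$.

Finally, fix $l$ and let $\Phi_l=\Psi_l^{-1}\circ\Psi$. In (\ref{prod}), the product of the factors with $i>l$ is a rotation up to $O(l^{-1/2})$. Hence, for $0<r\le r_{l+1}$,
\[
f^{-2}D\Psi(D\Psi)^T=F_l^{-2}\big(D\Psi_l(D\Psi_l)^T\big)\circ\Phi_l+O(l^{-1/2}).
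\]
The first term on the right is continuous on $\mathbb M$, and $l$ is arbitrary. So the left-hand side extends to the axis as a continuous positive definite matrix $A$. Since $(\Psi_*(f\,{\rm Id}))\circ\Psi=A/\sqrt{\det A}$, we obtain (iii).
\end{proof}

\section{Proof of Theorem \ref{main}.}

\subsection{A model on a half-cylinder.}

Let $T=50$. We work on $(-T,\infty)\times\T^2$, with coordinates $(t,z)$, $z=(x,y)$, and with the normalized measure on $\T^2=(\R/2\pi\Z)^2$. The Fourier coefficients of $u$ in $z$ are denoted by $u_q(t)$. Fix numbers $\rho_q=\rho_{-q}\ge0$ for $q\in\Z^2$.

A \emph{medium} consists of bounded continuous functions $a_1(t),a_2(t)\ge1$ and a real measurable function $V$ with $|V|\le1/2$. It defines the bilinear form
\[
\E(u,v)=\int\big(\partial_tu\,\partial_tv+a_1\partial_xu\,\partial_xv+a_2\partial_yu\,\partial_yv+(1+V)uv\big)+\sum_q\rho_qu_q(-T)v_{-q}(-T).
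\]
The corresponding operator is $H=-\partial_t^2-a_1\partial_x^2-a_2\partial_y^2+1+V$, with a Robin condition at $t=-T$. By coercivity,
\begin{equation}\label{energy}
\|H^{-1}F\|_{H^1}\le2\|F\|_{(H^1)'} .
\end{equation}
For $n\ge1$, let $U_n$ be the element of the form domain such that, for all $v$,
\begin{equation}\label{Un}
\E(U_n,v)=\int_{\T^2}v(-T,z)e^{inx}\,dz .
\end{equation}

\begin{prop}\label{screen}
There is an integer $N$ with the following property. For every $(\rho_q)$ there is a medium, with $(a_1,a_2)=(N^2,1)$ for $t\le T$, such that all the $U_n$, $n\ge1$, vanish for $t\ge T+5/2$.
\end{prop}

In the proof, $C$ denotes absolute constants, and inequalities are asserted for $N$, or $k$, larger than an absolute constant. A medium is \emph{free} on an interval if $V=0$ and $a_1,a_2$ are constant there. In that case we write
\[
\lambda_q=(1+a_1q_1^2+a_2q_2^2)^{1/2},\qquad e_q^\tau=e^{-\lambda_q(t-\tau)+iq\cdot z},\qquad e_q=e_q^0 .
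\]

\begin{defi}
Let $\mathcal N$ be a finite set of positive integers and $\bq:\mathcal N\to\Z^2$ an injective map. A medium is $\eta$-pure at $\tau$ (for $\bq$) if it is free on $[\tau,\infty)$ and if, for each $n\in\mathcal N$, some multiple of $U_n$ is within $\eta$ of $e^\tau_{\bq(n)}$ in $H^1(t>\tau)$.
\end{defi}

\subsection{Rearranging the frequencies.}

\begin{lemma}\label{seed}
For each $n\ge1$, let $\bq(n)\in\Z^2$ satisfy $|(N\bq_1(n),\bq_2(n))|\le(Nn)^{0.8}$. There is a real $V$, supported in $0\le t\le1$ and with $|V|\le1/4$, such that for the medium $(N^2,1,V)$ and for every $n$, a multiple of $U_n$ is within $\exp(-(Nn)^{0.81})$ of $e^T_{\bq(n)}$ in $H^1(t>T)$.
\end{lemma}

\begin{proof}
We rescale $x$, so that frequencies belong to $N\Z\times\Z$ and $\lambda_q=(1+|q|^2)^{1/2}$. The letter $p$ stands for $Nn$, and also for the frequency $(Nn,0)$. Let $H_0$ be the operator with $V=0$. Its inverse $G$ acts on the mode $q$ by the kernel
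\[
\frac{1}{2\lambda_q}\Big(e^{-\lambda_q|t-s|}+\vartheta_qe^{-\lambda_q(t+s+2T)}\Big),\qquad \vartheta_q=\frac{\lambda_q-\rho_q}{\lambda_q+\rho_q}\in[-1,1].
\]
A multiple $u$ of $U_n$ satisfies $u+GVu=e_p$. We shall use the subadditive weight $\omega$ and the amplitudes $S_p$ given by
\[
\omega(s)=20s+s^{0.95},\qquad S_p=\exp\big(-\omega(p)-p^{0.9}-p^{0.88}\big).
\]

\smallskip\noindent
{\it Step 1: the form of $V$.}
For each positive multiple $b$ of $N$, put
\[
b_1=\lfloor b^{0.82}\rfloor,\quad b_2=\lfloor b^{0.84}\rfloor,\quad b_3=\lfloor b^{0.86}\rfloor,\quad I_b=[b^{-0.1},b^{-0.1}+b^{-2}].
\]
The intervals $I_b$ are disjoint and move to the left as $b$ increases. We take $V=\sum_\xi V_\xi(t)e^{i\xi\cdot z}$, where $\xi=(\pm b,l)$ with $|l|\le b_1$, $V_{-\xi}=\overline{V_\xi}$, and $V_\xi$ is supported in $I_b$. The $V_\xi$ are constructed by induction on $b$, with
\begin{equation}\label{V1}
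\sum_{|\xi_1|=b}\|V_\xi\|_\infty e^{\omega(|\xi|)}\le\exp(-b^{0.88}/2).
\end{equation}
The sum of these bounds over $b$ is at most $1/4$.

Given $p$, write $V=V'+V''$, where $V'$ contains the terms with $|\xi_1|\le p/2$. Let $\varphi$ solve $(H_0+V')\varphi=0$ for $t>0$, with $\varphi=e_{\bq(n)}$ for $t\ge1$. It is obtained from the equations
\[
\varphi_q(t)=\delta_{q,\bq(n)}e^{-\lambda_qt}+\int_t^1\frac{\sinh\lambda_q(s-t)}{\lambda_q}(V'\varphi)_q(s)\,ds .
\]
Since $|\lambda_q-\lambda_{q-\xi}|\le|\xi|$, the integral operator has norm at most $1/4$ for the norm $\sum_q\sup_{[0,1]}e^{\lambda_qt}|\varphi_q|$. So $\varphi$ has norm at most $4/3$. The function $\varphi+GV'\varphi$ is a decaying solution for $H_0$. Evaluating it for $t\ge1$ gives
\begin{equation}\label{alpha}
\varphi+GV'\varphi=\sum_q\alpha^p_qe_q,\qquad\sum_q|\alpha_q^p|\le2 .
\end{equation}
Next let $\psi=-GV''e_p$. To the right of the support of $V''$, and in particular on the support of $V'$, we have $\psi=\sum A_q^pe_q$. Here, for $q=p+\xi$ with $|\xi_1|>p/2$,
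\begin{equation}\label{Aq}
A_q^p=-\frac1{2\lambda_q}\int V_\xi(s)e^{-\lambda_ps}\big(e^{\lambda_qs}+\vartheta_qe^{-\lambda_q(s+2T)}\big)\,ds ,
\end{equation}
and the other coefficients vanish. We shall arrange that
\begin{equation}\label{match}
\sum_qe^{-\omega(|q|)}\,|A_q^p-S_p\alpha_q^p|\le S_p\exp(-p^{0.82}).
\end{equation}

\smallskip\noindent
{\it Step 2: the choice of $V_\xi$.}
Fix $\xi=(-b,l)$. For an integer $d$ with $-b/2<d<b$, put $p=b+d$, $q=(d,l)$ and
\[
\mu_d^\pm=b-\lambda_p\pm\lambda_q=\pm g(\pm d)-\delta_d,\qquad g(d)=\sqrt{d^2+l^2+1}-d .
\]
Here $\delta_d=\lambda_p-p$ satisfies $0<\delta_d<1/b$ and $|\delta_{d+1}-\delta_d|\le2/b^2$. Consider the set of nodes
\[
\mathcal Z=\{\mu_d^+:-b_3\le d\le4b_1\}\cup\{\mu_d^-:-4b_1\le d\le b_3\}.
\]
The $\mu_d^+$ with $|d|\le b_1$ are called \emph{active}. The function $g$ is decreasing, with $g(d)g(-d)=l^2+1$ and $g'=-g/\lambda_q$. This gives the following facts.
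\begin{enumerate}
\item[(a)] An active node lies in $[(l^2+1)/(3b_1),\,3b_1]$, at distance at least $b^{-2}$ from all other nodes.
\item[(b)] The nodes with $|d|\le4b_1$ have modulus at most $10b_1$. A node with $|d|>4b_1$ is at distance at least $|d|$ from the active nodes.
\item[(c)] If $\pm d>4b_1$, then $|\mu_d^\pm|\le(l^2+1)/(6b_1)$, which is at most half of any active node.
\item[(d)] If $|d|>b_3$, then $|\mu_d^\pm|\le3|d|$.
\end{enumerate}
Let $\chi\ge0$ be supported in $I_b$, with integral one and $\|\chi^{(j)}\|_\infty\le b^{3(j+1)}$ for $j\le3b_3$. A convolution of normalized indicator functions has these properties. Put $\widehat\chi(\mu)=\int\chi e^{\mu s}ds$, so that $e^{-|\mu|}\le\widehat\chi(\mu)\le e^{|\mu|}$. For $|d|\le b_1$, set
\[
y_d=-\frac{2\lambda_qS_p\alpha_q^p}{S_b\,\widehat\chi(\mu_d^+)}\quad\text{if } d\in N\Z,\qquad y_d=0\quad\text{otherwise}.
\]
These numbers involve only terms of $V$ already constructed, since $p/2<b$. They satisfy $|y_d|\le e^{Cb_1}$. We define
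\[
P(\mu)=\sum_{|d|\le b_1}y_d\Big(\frac{\mu}{\mu_d^+}\Big)^{b_2}\prod_{\nu\in\mathcal Z\setminus\{\mu_d^+\}}\frac{\mu-\nu}{\mu_d^+-\nu},\qquad V_\xi(s)=S_be^{bs}P(-\partial_s)\chi(s).
\]
The degree of $P$ is at most $3b_3$, and its coefficients are at most $\exp(Cb_3\log b)$. Hence $\|V_\xi\|_\infty\le\exp(-\omega(b)-b^{0.88}+b^{0.87})$, which implies (\ref{V1}). Formula (\ref{Aq}) becomes
\begin{equation}\label{Aq2}
A_q^p=-\frac{S_b}{2\lambda_q}\Big((P\widehat\chi)(\mu_d^+)+\vartheta_qe^{-2T\lambda_q}(P\widehat\chi)(\mu_d^-)\Big).
\end{equation}
In particular, $A_q^p=S_p\alpha_q^p$ when $|d|\le b_1$.

\smallskip\noindent
{\it Step 3: proof of (\ref{match}).}
We first bound $P\widehat\chi$ away from the nodes. By (a) and (b), the nodes with $|d|\le4b_1$ contribute a factor at most $\exp(Cb_1\log b)$ to each term of $P(\mu)$ when $|\mu|\le3b$. A node of index $\pm j$, with $j>4b_1$, contributes at most $1+(|\mu|+3b_1)/j$.

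In case (c), the product of the latter factors is at most $\exp(Cb_1\log b)$, while the power is at most $2^{-b_2}$. In case (d), the product is at most $((5|d|)^{b_3}/b_3!)^2\le e^{10|d|}$, and the power is at most $\exp(Cb_2\log b)$. Therefore
\begin{equation}\label{Pb}
|(P\widehat\chi)(\mu_d^\pm)|\le e^{-b_2/2}\ \text{ in case (c)},\qquad |(P\widehat\chi)(\mu_d^\pm)|\le e^{14|d|}\ \text{ in case (d)}.
\end{equation}

Now fix $p$. Call $q=(d,l)$ \emph{matched} if $b=p-d>0$ and $|d|,|l|\le b_1$. These $q$ contribute nothing to (\ref{match}), and they include all $q$ with $|q|\le p^{0.82}/2$. By (\ref{alpha}), the remaining $\alpha_q^p$ contribute at most $2S_p\exp(-10p^{0.82})$. It remains to estimate the unmatched $A_q^p$.

Suppose that $\xi=(-b,l)$ with $p/2<b<2p$ and $|d|>b_1$.

If $d>0$, then $\log(S_b/S_p)\le20d+db^{-0.05}\le\omega(d)$, since $d<b$. The point $\mu_d^+$ is a zero of $P$ or falls under (c). The point $\mu_d^-$ is a zero of $P$ or falls under (d), and its term in (\ref{Aq2}) carries a factor at most $e^{-100d}$.

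If $d<0$, then $S_b/S_p\le e^{-20|d|}$, and each of $\mu_d^\pm$ is a zero of $P$ or falls under (c) or (d).

In both cases, (\ref{Aq2}) and (\ref{Pb}) give $e^{-\omega(|q|)}|A_q^p|\le2S_pe^{-b_2/2}$. There are $O(p^2)$ such terms.

For all other $\xi$ occurring in $V''$, we have $|q|\ge p$ and $|\xi|>p/2$. Since $|A_q^p|\le\|V_\xi\|_\infty e^{\lambda_q}$, their total contribution is at most $Ce^{-29p}$, whereas $S_p\ge e^{-21p}$. This proves (\ref{match}).

\smallskip\noindent
{\it Step 4: the true solution.}
Let $U=e_p+\psi-S_pGV'\varphi$. Using (\ref{alpha}), we find $U+GVU=e_p+GF$, where
\[
F=V'e_p+V''\psi-S_pV''GV'\varphi+V'\sum_q(A_q^p-S_p\alpha_q^p)e_q .
\]
Consider the norm $\|F\|_\omega=\sum_qe^{-\omega(|q|)}\sup_{[0,1]}|F_q|$. For this norm, $\|G\|\le1$, and multiplication by $V$ or $V'$ has norm at most $1/4$. As $V'$ is supported in $t\ge(p/2)^{-0.1}$, the first three terms of $F$ have norms at most
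\[
\exp(-\omega(p)-2^{0.1}p^{0.9}),\qquad e^{-2\omega(p/2)},\qquad S_pe^{-\omega(p/2)} .
\]
Note that $2\omega(p/2)=\omega(p)+(2^{0.05}-1)p^{0.95}$. Together with (\ref{match}), this gives $\|F\|_\omega\le S_p\exp(-p^{0.82})$.

Now $u-U=-G(1+VG)^{-1}F$, and for $t\ge1$,
\[
U=e_p+S_pe_{\bq(n)}+\sum_q(A_q^p-S_p\alpha_q^p)e_q .
\]
Between $t=1$ and $t=T$, the mode $q$ decays by the factor $e^{-49\lambda_q}$, which is at most $e^{-\lambda_q-\omega(|q|)}$. Hence
\[
\|u-S_pe_{\bq(n)}\|_{H^1(t>T)}\le CS_p\exp(-p^{0.82}).
\]
We divide by $S_pe^{-T\lambda_{\bq(n)}}$ and use $|\bq(n)|\le p^{0.8}$. Undoing the rescaling of $x$ only decreases the norm.
\end{proof}

\subsection{Extinguishing a square of frequencies.}

We return to the lattice $\Z^2$. The first lemma shows that purity survives a change of $a_1$ and $a_2$.

\begin{lemma}\label{change}
Let $H$ be free on $[\tau-\ell,\infty)$, with $\ell\ge1/k$, and $\eta$-pure at $\tau$. Let $H'$ coincide with $H$ for $t<\tau$, be free on $[\tau+d,\infty)$, and satisfy $|V'|\le\delta$ for $t>\tau$. Assume that the coefficients of both media are at most $k^3$, and that
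\[
\lambda(t):=(1+a_1'(t)q_1^2+a_2'(t)q_2^2)^{1/2}\in[k/2,3k]\qquad\text{for } t\ge\tau-\ell,\ q\in\bq(\mathcal N).
\]
Then $H'$ is $k^Ce^{3kd}(\eta+\delta+e^{-k\ell/4})$-pure at $\tau+d$.
\end{lemma}

\begin{proof}
Let $q=\bq(n)$, and let $u$ be the multiple of $U_n$ close to $e_q^\tau$. Let $Y$ be a decaying solution of $Y''=\lambda(t)^2Y$. The Riccati equation shows that $-Y'/Y\in[k/2,3k]$. We can therefore normalize $Y$ so that
\[
Y=e^{-\lambda_q(t-\tau)}+\vartheta e^{\lambda_q(t-\tau)}\ \text{ for } t\le\tau,\qquad|\vartheta|<1,\qquad Y(\tau+d)\ge\tfrac27e^{-3kd}.
\]
Let $\chi(t)$ vanish near $\tau-\ell$ and equal $1$ for $t\ge\tau-\ell/2$. Put $\tilde u=u+\chi(Ye^{iq\cdot z}-e_q^\tau)$. Then
\[
H'\tilde u-Hu=(H'-H)(u-e_q^\tau)+\mathbf 1_{t>\tau}V'Ye^{iq\cdot z}+[H,\chi]\big(\vartheta e^{\lambda_q(t-\tau)+iq\cdot z}\big).
\]
This has norm at most $k^C(\eta+\delta+e^{-k\ell/4})$ in $(H^1)'$. Apply (\ref{energy}) and divide by $Y(\tau+d)$.
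\end{proof}

The next lemma prescribes the low frequencies of all the $U_n$, $n\in\mathcal N$, by means of a single potential.

\begin{lemma}\label{kick}
Let $d=k^{-0.08}$. Let $H$ be free on $[\tau-d,\infty)$, with $a_1,a_2\in[1,2]$ there, and $\exp(-k^{0.92})$-pure at $\tau$. Assume that $Q=\bq(\mathcal N)$ lies in a square of side $k^{0.8}$ and in $\{k/2\le|q|\le2k\}$. Let
\[
\Sigma=\{q\in\Z^2:|q|\le10k\}\setminus(Q\cup-Q),\qquad\bq':\mathcal N\to\Sigma .
\]
One can add a real potential, supported in $\tau\le t\le\tau+1/k$ and bounded by $\exp(-k^{0.9}/2)$, with the following effect. For each $n\in\mathcal N$, a multiple of the new $U_n$ has norm at most $k$ in $H^1(t>\tau)$ and equals $\sum c_qe_q^\tau$ for $t\ge\tau+1/k$, where
\[
c_{\bq'(n)}=\exp(-k^{0.92}),\qquad c_q=0\ \text{ for all other } q\in\Sigma .
\]
\end{lemma}

\begin{proof}
Take $\tau=0$, and put
\[
I=[0,1/k],\qquad\epsilon=\exp(-k^{0.92}/5),\qquad\beta=\exp(-k^{0.9}),
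\]
\[
M=\lceil k\rceil^3,\qquad n_0=\lceil9k^{0.8}\rceil,\qquad J=\lceil k^{0.85}\rceil .
\]
The potential will be $B+W$, where $W$ is the unknown and
\[
B=\beta\,\mathbf 1_I(t)\sum_{\Xi\in\mathcal X}e^{i\Xi\cdot z},\qquad\mathcal X=\{\pm jM(1,h):1\le j\le J,\ 0\le h\le n_0\}.
\]

\smallskip\noindent
{\it Step 1: the equations.}
Let $G$ now be the Green operator with kernels $e^{-\lambda_q|t-s|}/(2\lambda_q)$. Let $\chi(t)$ vanish near $-d$ and equal $1$ for $t\ge-d/2$. For $F\in L^2(I\times\T^2)$ and $t\ge0$,
\[
H^{-1}F=GF+RF,\qquad RF=-H^{-1}[H,\chi]GF .
\]
Define the moments $m_q^\pm(F)=\int Fe^{\pm\lambda_qt-iq\cdot z}$. Then $RF$ depends only on the $m_q^-(F)$, and it is a decaying free solution for $t>-d/2$.

Let $\Pi$ be the projection on the frequencies in $\Sigma$. All other frequencies have $\lambda_q\ge k/2$, and so are damped by $e^{-kd/4}$ over a length $d/2$. Hence $R(1-\Pi)$ and $(1-\Pi)R$ have norm at most $\epsilon$ from $L^2(I\times\T^2)$ to $H^1(t>0)$.

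For $p\in Q$, let $u_p$ be the multiple of the old $U_n$ close to $e_p$, and put $u_{-p}=\overline{u_p}$. Write $\mathcal V=B+W$ and $\mathcal G=G+R$; the latter has norm at most $2$ on $L^2(I\times\T^2)$. The new solution is $u_p+H^{-1}F_p$, with
\[
F_p=-(1+\mathcal V\mathcal G)^{-1}\mathcal Vu_p .
\]
Let $c_q(v)$ be the coefficient of $e_q$ in a decaying free solution $v$. For $p\in\pm Q$ and $q\in\Sigma$, set
\[
\Phi(W)_{p,q,-}=m_q^-(F_p),\qquad\Phi(W)_{p,q,+}=m_q^+(F_p)+2\lambda_qc_q\big(u_p+R(1-\Pi)F_p\big).
\]
If the components with sign $-$ vanish, then $R\Pi F_p=0$. The components with sign $+$ are then $2\lambda_q$ times the coefficients of the new solution.

So we must solve $\Phi(W)=\mathsf y^*$. The only non-zero components of $\mathsf y^*$ are those with $(p,q)=\pm(\bq(n),\bq'(n))$ and sign $+$, and they equal $2\lambda_q\exp(-k^{0.92})$. We use the supremum norm on these vectors, which have at most $k^C$ components, and the $L^\infty$ norm on $W$.

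\smallskip\noindent
{\it Step 2: linearization.}
The function $F_p^\flat=-(1+BG)^{-1}Be_p$ has its frequencies in $p+M\Z^2$. Thus $\Pi F_p^\flat=0$ and $RF_p^\flat=O(\epsilon)$. For $W=0$ it follows that $F_p=F_p^\flat+O(\epsilon)$, whence
\begin{equation}\label{Phi0}
|\Phi(0)|\le k^C\epsilon .
\end{equation}
The derivative of $F_p$ in the direction $\dot W$ is $-(1+\mathcal V\mathcal G)^{-1}\dot W(1+\mathcal G\mathcal V)^{-1}u_p$, which equals
\[
-\dot We_p+B\mathcal G\dot We_p+\dot W\mathcal GBe_p+O\big((\|B\|^2+\|W\|+\epsilon)\|\dot W\|\big).
\]
Since $\Pi B\Pi=0$ and $\Pi Be_p=0$, both $\Pi BR$ and $RBe_p$ are $O(\epsilon)$. Therefore
\begin{equation}\label{DPhi}
\|D\Phi(W)-\mathcal L\|\le k^C(\beta^2+\|W\|+\epsilon),
\end{equation}
where, with $v=e^{\pm\lambda_qt-iq\cdot z}$,
\[
\mathcal L(W)_{p,q,\pm}=\int W\big(-e_pv+e_p\,GBv+v\,GBe_p\big).
\]

\smallskip\noindent
{\it Step 3: a right inverse of $\mathcal L$.}
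Put $g_\Xi(q)=(\lambda_{q+\Xi}^2-\lambda_q^2)^{-1}$. For $|q|\le10k$ and $t$ in the middle third $I'$ of $I$,
\[
GB\big(e^{\pm\lambda_qt+iq\cdot z}\big)=\beta\sum_\Xi g_\Xi(q)e^{\pm\lambda_qt+i(q+\Xi)\cdot z}+O(\beta e^{-k}).
\]
Indeed, the formula would be exact without the cut-off $\mathbf 1_I$, and $\lambda_{q+\Xi}\ge M/2$.

Fix $p_0\in\pm Q$ and $q_0\in\Sigma$, and let $\xi=q_0-p_0$. Consider
\[
W=\phi(t)\sum_\Xi w_\Xi e^{i(\xi-\Xi)\cdot z},\qquad\mathsf g=\sum_\Xi w_\Xi g_\Xi,
\]
with $\phi$ supported in $I'$. We integrate in $z$ and use $M>24k$. Up to $O(\beta e^{-k}\|W\|)$, the component $\mathcal L(W)_{p,q,\pm}$ vanishes if $q-p\ne\xi$, and otherwise equals
\begin{equation}\label{LW}
\beta\big(\mathsf g(p)+\mathsf g(-q)\big)\int\phi(t)e^{(-\lambda_p\pm\lambda_q)t}dt .
\end{equation}
Since $\lambda_{q_0}\ge1$, there is a $\phi$ with $|\phi|\le k^C$ for which the two integrals at $(p_0,q_0)$ are $(1,0)$, and another for which they are $(0,1)$.

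The points $p$ and $-q$ in (\ref{LW}) are lattice points in four squares of side $k^{0.8}$, and $-q_0\notin\pm Q$. A product of Lagrange polynomials in the two coordinates gives a polynomial $P$ which is $1$ at $-q_0$ and $0$ at all the other points. Its degree is at most $n_0$, and its coefficients are at most $\exp(Cn_0\log k)$. We claim that the $w_\Xi$ can be chosen so that
\begin{equation}\label{approx}
|\mathsf g(q)-P(q)|\le e^{-J}\ \text{ for }|q|\le10k,\qquad\sum|w_\Xi|\le\exp(CJ\log k).
\end{equation}
For $\Xi=jM(1,h)$ we have
\[
g_\Xi(q)=\frac{1}{jM^2(a_1+h^2a_2)}\cdot\frac1{j+s_h(q)},\qquad s_h(q)=\frac{2(a_1q_1+ha_2q_2)}{M(a_1+h^2a_2)}=O(k^{-2}).
\]
By inverting Vandermonde matrices with integer nodes $h$, we write $P=\sum_{h,l\le n_0}c_{hl}s_h^l$, with $|c_{hl}|\le\exp(Cn_0\log k)$.

Let $\pi(s)=\prod_{j=1}^J(1+s/j)$; its coefficients are positive, with sum $J+1$. Let $\pi_l$ be the part of $s^l\pi(s)$ of degree less than $J$. For $s=O(k^{-2})$,
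\[
|\pi_l(s)/\pi(s)-s^l|\le2(J+1)|s|^J\le k^{-J}.
\]
Moreover $\pi_l/\pi$ is a combination of the functions $1/(j+s)$. Its coefficients $\pi_l(-j)/\pi'(-j)$ are at most $\exp(CJ\log k)$. Substituting $(\pi_l/\pi)(s_h)$ for $s_h^l$ in $P$ proves (\ref{approx}).

By (\ref{LW}) and (\ref{approx}), each basis vector is equal to $\beta^{-1}\mathcal L(W)$, up to $k^Ce^{-J}$, for some $W$ of size $\exp(CJ\log k)$. A Neumann series then gives a right inverse $\mathcal S$ of $\mathcal L$ with
\[
\|\mathcal S\|\le\beta^{-1}\exp(k^{0.86}).
\]

\smallskip\noindent
{\it Step 4: conclusion.}
Consider the real subspace defined by $\mathsf y_{-p,-q,\pm}=\overline{\mathsf y_{p,q,\pm}}$. It contains $\mathsf y^*$, and $\Phi(W)$ for every real $W$. On this subspace, ${\rm Re}\,\mathcal S$ is still a right inverse of $\mathcal L$. By (\ref{Phi0}) and (\ref{DPhi}), the map
\[
\mathsf y\mapsto\mathsf y+\mathsf y^*-\Phi({\rm Re}\,\mathcal S\mathsf y)
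\]
is a contraction of the ball of radius $\epsilon^{1/2}$. Its fixed point gives a real solution $W$ with $\|W\|\le\epsilon^{1/3}$. The bounds on $B+W$ and on the $H^1$ norm follow.
\end{proof}

\begin{lemma}\label{kill}
Assume that $\bq(n)=\bq^0(n)+(0,\lfloor k\rfloor)$, with $\bq^0(n)\in[0,k^{0.8}]^2$. Let $H$ be free on $[\tau-k^{-0.02}/2,\infty)$, with $a_1=a_2=1$ there and coefficients at most $k^3$ everywhere. Assume that $H$ is $\exp(-k^{0.94})$-pure at $\tau$.

Then $H$ can be modified on $[\tau,\tau+Ck^{-0.01}]$ so that the $U_n$, $n\in\mathcal N$, vanish beyond this interval. On this interval, $|V|\le\exp(-k^{0.9}/2)$ and $1\le a_1,a_2\le1+5k^{-0.01}$, and $a_1,a_2$ depend only on $k$ and $\tau$.
\end{lemma}

\begin{proof}
Put $\varepsilon=k^{-0.01}$, $k'=(1+\varepsilon)k$ and $d=k^{-0.08}$. On $[\tau,\tau+d]$, move $(a_1,a_2)$ linearly to $(1,(1+2\varepsilon)^2)$, and keep it constant afterwards. By Lemma \ref{change}, the medium is $\exp(-k^{0.92})$-pure at $\tau+2d$. We apply Lemma \ref{kick} at that point, with $\bq'(n)=\bq^0(n)+(\lfloor k'\rfloor,0)$.

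We have $\lambda_{\bq'(n)}\le(1+\varepsilon)k+Ck^{0.8}$, whereas $\lambda_q\ge(1+2\varepsilon)(k-1)$ for all $q\notin\Sigma$. The difference is at least $\varepsilon k/2$. So at $\tau'=\tau+2d+k^{-0.02}$, the medium is pure for $\bq'$, with error at most
\[
Ck\exp(k^{0.92}-k^{0.97}/2)\le\exp(-(k')^{0.94}).
\]
It is also free on $[\tau'-(k')^{-0.02}/2,\infty)$. We may therefore repeat the step with $k'$ and $\tau'$, exchanging the roles of $x$ and $y$, and so on.

The resulting sequences satisfy $k_{i+1}^{0.01}\ge k_i^{0.01}+1/200$ and $\tau_{i+1}-\tau_i\le2k_i^{-0.02}$. Hence $\tau_i$ increases to a limit $\tau_\infty\le\tau+Ck^{-0.01}$. The media converge uniformly, and the limit has $a_1=a_2=1$ and $V=0$ for $t\ge\tau_\infty$. The corresponding functions $U_n^{(i)}$ converge to $U_n$ in $H^1$. Purity at $\tau_i$ implies
\[
\|U_n^{(i)}\|_{L^2(t>\tau_i)}\le Ck_i^{-1}\|U_n^{(i)}\|_{H^1}\longrightarrow0 .
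\]
Thus $U_n=0$ for $t>\tau_\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{screen}.}

For $j\ge0$, put
\[
P_j=N^{(1.2)^j},\qquad k_j=P_j^{0.79},\qquad\tau_j=T+1+2^{-j},\qquad\mathcal N_j=\{n:P_j\le Nn<P_{j+1}\}.
\]
The lattice points with $0\le Nq_1\le2P_j^{0.6}$ and $0\le q_2\le2P_j^{0.6}$ number at least $4P_{j+1}/N$. Choose an injection $\bq^0$ of $\mathcal N_j$ into this set, and put $\bq(n)=\bq^0(n)+(0,\lfloor k_j\rfloor)$. These frequencies satisfy the hypotheses of Lemma \ref{seed}, and those of Lemma \ref{kill} with $k=k_j$.

Let $H^\circ$ be the medium given by Lemma \ref{seed}. It is free on $[1,\infty)$ and, for each $\mathcal N_j$, it is $\exp(-k_j^{1.02})$-pure at $T$. We modify it by letting $a_1$ decrease linearly from $N^2$ to $1$ on $[T,T+1]$.

Fix an integer $L$. For $j=L,L-1,\dots,0$, in this order, we insert in $[\tau_j,\tau_j+2^{-j-1}]$ the layer given by Lemma \ref{kill} for $\mathcal N_j$. Let us check that this is possible.

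When $j$ is reached, the medium is free on $[\tau_j-2^{-j-2},\infty)$. It agrees with $H^\circ$ for $t<T$. For $t>T$, its potential is at most
\[
\exp(-k_{j+1}^{0.9}/2)=\exp(-k_j^{1.08}/2).
\]
Its coefficients are at most $N^2\le k_j^3$, and $\lambda(t)\in[k_j/2,3k_j]$ for $q\in\bq(\mathcal N_j)$. We compare it with $H^\circ$ by Lemma \ref{change}, with $\tau=T$, $\ell=49$ and $d=\tau_j-T\le2$. This shows that it is $e^{-k_j}$-pure at $\tau_j$. So Lemma \ref{kill} applies, and its layer fits in the allotted interval when $N$ is large.

The layers inserted later lie where the $U_n$, $n\in\mathcal N_j$, already vanish, so they leave these functions unchanged. We obtain a medium for which $U_n^L=0$ on $t\ge T+5/2$ whenever $Nn<P_{L+1}$.

Now let $L\to\infty$. The coefficients $a_1,a_2$ in the $j$-th layer are independent of $L$ and differ from $1$ by at most $5k_j^{-0.01}$. So $a_1$ and $a_2$ converge uniformly to continuous functions. Along a subsequence, the potentials converge weak-$*$ in $L^\infty$. Along a further subsequence, each $U_n^L$ converges weakly in the form domain and, its support being bounded, strongly in $L^2$. We can pass to the limit in (\ref{Un}), and the limit medium has the required property. \qed

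\subsection{End of the proof of the main theorem.}

\noindent{\it The conductivity $\gamma^0$.}
Let $f$ and $\Psi$ be as in Lemma \ref{snow}, and let $y$ be the polar angle of $\zeta$. For $r\le1$, define $t(r)$ by $t'=1/(rf)$ and $t(1)=-T-1$. By Lemma \ref{snow}(i), $t_0=t(0)$ is finite. In the coordinates $(t,x,y)$, the conductivity $f\,{\rm Id}$ becomes ${\rm diag}(1,a_1,a_2)$, with
\[
a_1=(rf)^2,\qquad a_2=f^2 .
\]
Extend $t(r)$ smoothly to $[1,3]$, with $t'>0$, $t(2)=-T$ and $t(3)=T+3$. Extend $a_1,a_2$ to positive continuous functions on $(t_0,-T]$ with values $N^2$ and $1$ at $-T$. Let
\[
\rho_q=\min\Big\{\int_{t_0}^{-T}\big(|Y'|^2+(a_1q_1^2+a_2q_2^2)|Y|^2\big)dt\ :\ Y(-T)=1\Big\},
\]
and let $Y_q$ be the minimizer. For $t\ge-T$, we use the medium which Proposition \ref{screen} associates with $(\rho_q)$.

Let $\iota$ be a smooth embedding of $\{r\le3\}$ into $\mathcal O$. Put $D=\iota(\{r<3\})$ and $K=\iota\Psi(\{r=0\})$. By means of $\iota\circ\Psi$, we transport to $D$ the conductivity ${\rm diag}(1,a_1,a_2)$ and the density $(1+V)\mathbf 1_{t>-T}$. We obtain a function $0\le m\in L^\infty(D)$ and, by Lemma \ref{snow}(iii), a \emph{continuous} conductivity $\gamma^0$ on $\overline D$. We normalize $\E_D$ by the same constant as the measure on $\T^2$.

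The space $H^1(D)$ corresponds exactly to the functions of finite energy on $(t_0,T+3)\times\T^2$. Indeed, such a function lies in $L^2(D)$, since the interval is bounded and the volume element is at most $Cr^2f^4\,dt\,dz\le C\,dt\,dz$. It thus lies in $H^1(D\setminus K)$. This space equals $H^1(D)$, because by Lemma \ref{snow}(ii) almost every line parallel to a coordinate axis misses $K$.

\smallskip\noindent{\it Hypothesis (i) of Lemma \ref{conf}.}
Extend $U_n$ to $t<-T$ by $(U_n)_q(t)=(U_n)_q(-T)Y_q(t)$. Then $U_n\in H^1_0(D)$, and by the definition of $\rho_q$,
\begin{equation}\label{test}
\E_D(U_n,v)=\int_{\T^2}v(-T,z)e^{inx}dz\qquad\text{for all } v\in H^1(D).
\end{equation}
Let $u$ be a real solution in $D$. Taking $v=u$ gives $u_{(n,0)}(-T)=0$ for all $n\ne0$. For $t<-T$, we have $u_q(t)=u_q(-T)Y_q(t)$, since $u$ minimizes the energy in that region. So the average of $u$ in $y$ is independent of $x$ there. As $u$ is continuous, letting $t\to t_0$ shows that $u$ is constant on $K$. This applies to $c>0$ as well, and (i) follows.

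\smallskip\noindent{\it Hypothesis (ii) of Lemma \ref{conf}.}
Let $Y_*$ solve $Y_*''=a_1Y_*$ on $(t_0,-T)$, with $Y_*(-T)=0$ and $Y_*'(-T)=1$, and extend it by zero for $t>-T$. Since $a_1$ is bounded, $Y_*$ is Lipschitz up to $t_0$. So $Y_*\cos x$ belongs to $H^1(D)\cap C(\overline D)$. Put
\[
w={\rm Re}\,U_1-Y_*(t)\cos x .
\]
By (\ref{test}) and an integration by parts, $w$ is a solution in $D\setminus K$, and so is continuous there. It is also continuous near $K$, where ${\rm Re}\,U_1$ is a solution. It vanishes for $t\ge T+5/2$.

Moreover $w\ne0$. Otherwise ${\rm Re}\,U_1$ would vanish on $t=-T$. By (\ref{test}), it would have zero energy and hence be zero, which contradicts $Y_*\ne0$.

\smallskip\noindent{\it Extension to $\Omega$.}
For small $s$, put $\gamma_s=(c+sw)^2\gamma^0$ on $\overline D$. Near $\partial D$, this is independent of $s$. We extend it, independently of $s$, to a continuous conductivity on $\overline\Omega$ which equals $\gamma$ outside $\mathcal O$. Let $\Lambda^D_{\gamma_s}$ be the DN map of $D$. For real $g$, the Dirichlet principle gives
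\[
\langle\Lambda_{\gamma_s}g\,|\,g\rangle=\min_{v_{|\partial\Omega}=g}\Big(\int_{\Omega\setminus D}\gamma_s\nabla v\cdot\nabla v\,dX+\langle\Lambda^D_{\gamma_s}v_{|\partial D}\,|\,v_{|\partial D}\rangle\Big).
\]
By Lemma \ref{conf}, the right-hand side does not depend on $s$. By polarization, neither does $\Lambda_{\gamma_s}$.

\section{On the absence of isometries.}

As in \cite{DHKN}, we separate the conductivities by their volume. Formula (\ref{push}) gives $\det(\Psi_*\gamma)\circ\Psi=\det\gamma/|\det D\Psi|$. Hence $\int_\Omega\det\gamma\,dX$, which is the volume of the metric $(\det\gamma)\gamma^{-1}$, takes the same value on isometric conductivities. For our family,
\begin{equation}
\int_\Omega\det\gamma_s\,dX=\text{const}+\int_D(c+sw)^6\det\gamma^0\,dX .
\end{equation}
Since $w\ne0$, this is a polynomial of degree six in $s$. It is strictly monotone on an interval $(0,s_0)$, and the corresponding $\gamma_s$ are pairwise non-isometric. The proof of Theorem \ref{main} is complete. \qed

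\begin{rem}
The construction takes place inside a ball, so it applies to every compact three-dimensional manifold with boundary. It yields neither H\"older continuous nor scalar conductivities. It is also specific to dimension three, where a set of codimension two has only a line of frequencies. We leave these three extensions open.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ALP} K. Astala, M. Lassas, L. P\"aiv\"arinta, \emph{Calder\'on's inverse problem for anisotropic conductivity in the plane}, Comm. Partial Differential Equations 30 (2005).
\bibitem{CR} P. Caro, K. Rogers, \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi 4 (2016).
\bibitem{DEHKN} T. Daud\'e, A. Enciso, B. Helffer, N. Kamran, F. Nicoleau, \emph{A sharp regularity threshold for uniqueness in Riemannian Calder\'on-type problems}, arXiv:2605.21705.
\bibitem{DHKN} T. Daud\'e, B. Helffer, N. Kamran, F. Nicoleau, \emph{Global counterexamples to uniqueness for a Calder\'on problem with $C^k$ conductivities}, arXiv:2406.14063.
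\bibitem{DKN} T. Daud\'e, N. Kamran, F. Nicoleau, \emph{On non-uniqueness for the anisotropic Calder\'on problem with partial data}, arXiv:1901.10467.
\bibitem{DM} G. David, S. Mayboroda, \emph{Good elliptic operators on Cantor sets}, arXiv:2007.01745.
\bibitem{DT} G. David, T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. 315 (1999).
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd edition, Springer, 1983.
\bibitem{GLU} A. Greenleaf, M. Lassas, G. Uhlmann, \emph{On nonuniqueness for Calder\'on's inverse problem}, Math. Res. Lett. 10 (2003).
\bibitem{KLP} S. Krymskii, A. Logunov, F. Pagano, \emph{Eigenfunctions with double exponential rate of localization}, arXiv:2501.15354.
\bibitem{LeU} J. Lee, G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989).
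\bibitem{Liu} M. Liu, \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, arXiv:2612.10207.
\bibitem{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).
\bibitem{O1} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 24 September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 23 September 2026, github.com/openai/math.
\bibitem{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963).
\bibitem{Rev} \emph{Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.
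\bibitem{SU} J. Sylvester, G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).
\end{thebibliography}

\end{document}
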